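# Uniqueness of positive radial solutions of the Schrödinger–Poisson system for arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the repulsive Schrödinger–Poisson system $-\Delta u+\omega u+\lambda\phi u=u^p$, $-\Delta\phi=u^2$ in $\mathbb R^3$ has exactly one positive radial solution for every $\lambda>0$, $\omega\ge0$ and $5/2\le p<5$. We prove nondegeneracy and find the exact range of masses of these solutions. For $p$ close to $5$, and all $\lambda$ and $\omega$, we show that ground states are radial, hence unique. When the Poisson equation involves the $q$-Laplacian with $7/3\le q<3$, radial uniqueness holds in the whole range where Du, Su and Wang proved existence for every $\lambda$.

## 1. Introduction

We study
$$-\Delta u+\omega u+\lambda\phi u=|u|^{p-1}u,\qquad -\Delta_q\phi=u^2\qquad\text{in }\mathbb R^3,\tag{1}$$
where $\lambda>0$ and $2\le q<3$. For $\omega=1$ this is the system of Du, Su and Wang [DSW], with their $(p,s,r)$ equal to $(2,2,p+1)$. They find a nontrivial solution for every $\lambda>0$ when
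$$p_q:=\frac{3q+2}{3q-2}<p<5 .$$

### Previous results

For the classical system $q=2$, the existence theory is well developed.

* For $\omega=1$, Ruiz [R] found a positive radial solution for all $\lambda>0$ when $2<p<5$. He found at least two when $1<p<2$ and $\lambda$ is small.
* Ground states, meaning nontrivial solutions of least action, exist for $2<p<5$. See [AP] for $\omega>0$ and [IR] for $\omega=0$. Their limit as $\lambda\to\infty$ is studied in [LM].
* For $7/3<p<5$, Bellazzini, Jeanjean and Luo [BJL] found solutions with small prescribed mass $\int u^2$. They conjectured that their mountain pass level is not a critical value for large mass.

Much less is known about uniqueness. For $\lambda=0$ it is Kwong's theorem [K]. For $\lambda>0$, the uniqueness and symmetry results I know of are perturbations of that case, such as the radial symmetry of small-mass minimizers in [GPV]. The repulsive Coulomb term has the wrong sign for both rearrangement and moving planes.

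Radial symmetry of ground states is stated as open in [IR] and [BJL]. For $\omega=0$, Mercuri, Moroz and Van Schaftingen [MMV, §1.5] list as open the symmetry of minimizers and their uniqueness, even within the radial class. Recent work such as [MMP] concerns existence and multiplicity.

### New results

A *positive radial solution* is a radial pair $u\in C^2$, $\phi\in C^1$ solving (1), the second equation weakly, with $u>0$, $\nabla u\in L^2$, and $u,\phi\to0$ at infinity. By standard regularity, this covers every nontrivial nonnegative radial weak solution of finite energy.

**Theorem 1 (uniqueness).** *Assume one of the following.*

* **(A)** $q=2$, $\ 5/2\le p<5$, $\ \omega\ge0$.
* **(B)** $7/3\le q<3$, $\ p_q<p<5$, $\ \omega>0$.

*Then, for every $\lambda>0$, system (1) has exactly one positive radial solution $u_\omega$.*

The remaining results concern case (A). The linearization at $u=u_\omega$, acting on real functions in $H^1$, is
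$$\mathcal L\xi=-\Delta\xi+(\omega+\lambda\phi-pu^{p-1})\xi+2\lambda u(-\Delta)^{-1}(u\xi).$$

**Theorem 2 (nondegeneracy).** *On radial functions, $\mathcal L$ has Morse index one and trivial kernel. If $3\le p<5$, then on all of $H^1$ it has Morse index one and kernel $\operatorname{span}\{\partial_1u,\partial_2u,\partial_3u\}$.*

**Theorem 3 (sharp mass threshold).** *Fix $\lambda>0$ and put $c_*=\int u_0^2$, which is finite. The map $\omega\mapsto\int u_\omega^2$ is a decreasing homeomorphism from $[0,\infty)$ onto $(0,c_*]$. If $0<c\le c_*$, there is exactly one pair $(\omega,u)$ with $\omega\in\mathbb R$ and $u$ a positive radial solution of mass $c$. If $c>c_*$, there is none.*

**Theorem 4 (symmetry of ground states).** *There is $p_0<5$ such that, for all $p\in(p_0,5)$, all $\lambda>0$ and all $\omega\ge0$, the real ground states are exactly the functions $\pm u_\omega(\cdot-y)$, $y\in\mathbb R^3$.*

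For $q=2$, write
$$T=\int|\nabla w|^2,\qquad M=\int w^2,\qquad D=\iint\frac{w(x)^2w(y)^2}{4\pi|x-y|},\qquad \Pi=\int|w|^{p+1}.$$
Lions' inequality $\int|w|^3\le(TD)^{1/2}$ (see [IR, §2]), together with the Sobolev and Hölder inequalities, gives the Coulomb–Sobolev inequality
$$\Pi\le C\,T^{(5p-7)/6}D^{(5-p)/6}.\tag{2}$$

**Corollary 5.** *For $5/2\le p<5$, the optimizer of (2) among radial functions is unique up to multiples and dilations. For $p_0<p<5$, every optimizer of (2) is a translate of a radial one.*

This answers the questions of [IR] and [MMV] for the three-dimensional Coulomb case in these ranges of $p$. None of the results requires $\lambda$ to be small, and Theorems 1–3 include the cubic equation. For $q=2$ I do not settle the range $2\le p<5/2$, and $p_0$ is not explicit.

### Method

Given a positive radial solution $u$, we freeze its potential $V=\omega+\lambda\phi$. We show that $u$ minimizes the radial Sobolev quotient of $-\Delta+V$. Convexity of the Coulomb energy in $u^2$, combined with the scaling of [R, DSW], then rules out a second solution.

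For the frozen equation we use the generalized Pohozaev function and comparison argument of Shioji and Watanabe [SW], which build on Yanagida [Y]. That method needs a sign condition on $V$, and here $V$ depends on the unknown solution. The main new estimate, Lemma 7, shows that the Poisson equation forces this condition for every $\lambda$.

## 2. The frozen potential

In Sections 2 and 3 we assume (A) or (B) and fix a positive radial solution $(u,\phi)$. Put
$$\nu=\frac1{q-1},\qquad \gamma=2\nu-1\in(0,1],\qquad m(r)=\int_0^r s^2u^2\,ds,\qquad V=\omega+\lambda\phi .$$
The Poisson equation gives
$$V(r)=\omega+\lambda\int_r^\infty m(s)^\nu s^{-\gamma-1}\,ds .\tag{3}$$
Thus $V$ is bounded and decreasing, and $V\ge c/(1+r)$.

Let $\mathcal H$ be the space of radial $w\in D^{1,2}(\mathbb R^3)$ with
$$\|w\|_V^2=\int(|\nabla w|^2+Vw^2)<\infty .$$
For radial $w$ vanishing at infinity, Cauchy–Schwarz gives
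$$w(r)^2\le 2r^{-3/2}\Big(\int_r^\infty sw^2\,ds\Big)^{1/2}\Big(\int_r^\infty s^2w'^2\,ds\Big)^{1/2}.\tag{4}$$

The embedding $\mathcal H\subset L^{p+1}$ is compact. For $\omega>0$ this is Strauss' lemma. For $\omega=0$, (4) gives, for $R\ge1$,
$$\int_{|x|>R}|w|^{p+1}\le CR^{1-3(p-1)/4}\|w\|_V^{p+1}.$$
The exponent of $R$ is negative, so Rellich's theorem gives compactness.

We consider the frozen equation
$$-\Delta w+Vw=w^p,\qquad w>0\ \text{radial}.\tag{5}$$

**Lemma 6.** *Let $w=u$, or let $w\in\mathcal H$ solve (5). Then $w,w',w''=O(e^{-\varepsilon\sqrt r})$ for some $\varepsilon>0$. In particular $u\in H^1\cap\mathcal H$.*

*Proof.* We have $w^{p-1}=o(V)$ at infinity. This is clear if $\omega>0$. If $\omega=0$, then $\int_0^\infty su^2\,ds=\phi(0)<\infty$. So (4) gives $w=O(r^{-3/4})$ in both cases, and $3(p-1)/4>1$.

Hence $v=rw$ satisfies $v''\ge cv/r$ on some interval $[R,\infty)$ with $R\ge1$. Being convex and $o(r)$, $v$ is nonincreasing there. It tends to $0$, since otherwise $v'\to+\infty$. For small $\varepsilon=\varepsilon(c)$, the maximum principle gives
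$$v(r)\le v(R)e^{\varepsilon(\sqrt R-\sqrt r)}.$$
The derivative bounds follow from $v''=O(v)$, after decreasing $\varepsilon$. ∎

Define
$$\alpha=\frac4{p+3},\quad \beta=(p-1)\alpha,\quad \eta=2\alpha-1=\frac{5-p}{p+3},\quad K=\frac{\eta(1-\eta^2)}2,\quad \delta=\beta-\gamma .$$
These constants satisfy
$$\text{(A): }\ \delta\ge\tfrac1{11},\quad 0<K<\tfrac2{11};\qquad\qquad \text{(B): }\ \delta>\tfrac16,\quad 0<K<\tfrac7{36}.\tag{6}$$
In case (A), $\beta\ge12/11$ and $\eta\le5/11$, so $K\le240/1331$. In case (B), $K\le1/(3\sqrt3)$ and
$$\delta>\frac4{3q-1}-\frac{3-q}{q-1}.$$
The right side increases with $q$ and equals $1/6$ at $q=7/3$.

**Lemma 7.** *Let $\Theta(r)=r^2(\beta V+rV')$. If $\Theta(r)=K$, then $\Theta'(r)>0$.*

*Proof.* For $r>0$ put
$$Y=r^2V,\quad \sigma=-\frac{rV'}V,\quad \chi=\gamma-\sigma,\quad \mu=\frac{rm'}m,\quad Z=\nu\mu\sigma,\quad a=2\sqrt Y .$$
By (3), $\sigma V=\lambda m^\nu r^{-\gamma}$ and $0<\chi<\gamma$. Also $(rV')'=(\nu\mu-\gamma)V'$. Therefore
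$$\Theta=(\delta+\chi)Y,\qquad r\Theta'=Y\big[2\chi+\delta(2-\sigma)-Z\big].$$
We must show that
$$Z<2\chi+\delta(2-\sigma)\qquad\text{whenever }(\delta+\chi)Y=K.\tag{7}$$

We first bound the charge outside radius $r$ from below. On $[r,\infty)$, the function $v(s)=su(s)$ satisfies $v''\le V(r)v$. By the maximum principle, $v(r(1+t))^2\ge v(r)^2e^{-at}$ for $t\ge0$. Hence
$$m(r(1+t))\ge m(r)\big(1+\mu E(t)\big),\qquad E(t)=\int_0^te^{-as}ds\le t .$$
Inserting this in (3) and using $\omega\ge0$ gives
$$1\ge\sigma\int_0^\infty(1+\mu E)^\nu(1+t)^{-\gamma-1}dt .$$
Multiply by $\gamma$ and integrate by parts. For every $r>0$ we obtain
$$\chi\ge Z\int_0^\infty(1+\mu E)^{\nu-1}(1+t)^{-\gamma}e^{-at}\,dt .\tag{8}$$
Now assume $(\delta+\chi)Y=K$.

*Case (A).* Here $\nu=\gamma=1$. With $\xi=\chi/\delta$, (6) gives $a^2<8/(1+\xi)$. In particular $y:=a+1\in[1,4]$. We have
$$\frac1{1+t}\ge e^{-t}\Big(1+\frac{t^2}{2(1+t)}\Big)\ge e^{-t}+\frac{t^2}2e^{-2t}.$$
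So the integral in (8) is at least $y^{-1}+(y+1)^{-3}$. On $[1,4]$,
$$(y+1)^3+y=y^2\big(y+3+4y^{-1}+y^{-2}\big)\le9y^2 .$$
It follows that
$$\frac Z\chi\le y-\frac{y^2}{(y+1)^3+y}\le a+\frac89 .$$
By the AM–GM inequality, $3.4\xi+1.44\xi^3\ge4.4\xi^2$. Hence
$$(1+\xi)\big(1+\tfrac65\xi\big)^2=1+3.4\xi+3.84\xi^2+1.44\xi^3>8\xi^2 .$$
Thus $a\xi<1+\frac65\xi$, that is, $a\chi<\delta+\frac65\chi$. Since $\frac65+\frac89=\frac{94}{45}<\frac{23}{11}\le2+\delta$, we get
$$Z<\delta+(2+\delta)\chi .$$
This is (7), because $2-\sigma=1+\chi$.

*Case (B).* Using $1+\mu E\le e^{\mu t}$ and $1+t\le e^t$ in (8) gives
$$Z\le\chi\big(a+\gamma+(1-\nu)\mu\big).$$

We next bound $\mu$. Since $\sigma<1$ everywhere, $sV(s)$ is increasing. For $s<r$ we therefore have
$$(s^2u'/u)'\le s^2V(s)\le sY/r,$$
so $u'/u\le Y/(2r)$ on $(0,r)$. For $0<t<1$ this gives
$$u(tr)^2\ge e^{-Y(1-t)}u(r)^2\ge t^Yu(r)^2 .$$
Integrating, we find $\mu\le3+Y$. Consequently
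$$Z-2\chi\le\chi\big(2\sqrt Y-\nu+(1-\nu)Y\big).$$

For $\frac12\le\nu\le1$ we have $(\nu+\frac16)(2-\nu)\ge1$, so $2\sqrt Y\le\nu+\frac16+(2-\nu)Y$. Also, by (6),
$$\chi Y=\frac{K\chi}{\delta+\chi}<\frac67K<\frac16 .$$
Therefore
$$Z-2\chi\le\frac\chi6+(3-2\nu)\chi Y<\frac{\chi+3-2\nu}6=\frac{2-\sigma}6<\delta(2-\sigma).\qquad∎$$

## 3. Every solution minimizes its frozen problem

**Proposition 8.** *If $w\in\mathcal H$ and $\|w\|_{p+1}=\|u\|_{p+1}$, then $\|w\|_V\ge\|u\|_V$.*

*Proof.* By compactness, $\|w\|_V/\|w\|_{p+1}$ has a nonnegative minimizer in $\mathcal H$. A multiple of it is a positive classical solution of (5). So it suffices to show that (5) has only one solution in $\mathcal H$.

Let $k=(p+1)\alpha=4-2\alpha$, so that $k>2$. For a solution $w\in\mathcal H$ of (5), set
$$J[w]=r^k\Big(w'^2+\frac{2\alpha}rww'+\Big(\frac{\alpha\eta}{r^2}-V\Big)w^2+\frac2{p+1}w^{p+1}\Big).$$
When we differentiate and use (5), the terms in $w'^2$, $ww'$ and $w^{p+1}$ cancel, leaving
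$$J[w]'=r^{k-3}(K-\Theta)w^2 .\tag{9}$$
The function $J[w]$ vanishes at $0$ and, by Lemma 6, at infinity. Since $\Theta(0)=0$, Lemma 7 shows that $K-\Theta$ changes sign at most once, from positive to negative. Hence
$$J[w]>0\quad\text{on }(0,\infty).\tag{10}$$

Suppose that $w_1,w_2\in\mathcal H$ are distinct solutions of (5). By uniqueness for the radial initial value problem, we may assume $w_2(0)<w_1(0)$. The ratio $z=w_2/w_1$ satisfies
$$(r^2w_1^2z')'=r^2w_1w_2\,(w_1^{p-1}-w_2^{p-1}).$$
So $z'>0$ near $0$, and if $z'$ has a first positive zero $r_1$, then $z(r_1)>1$.

The function $G=z^2J[w_1]-J[w_2]$ vanishes at $0$, and (9) gives $G'=2zz'J[w_1]$. Thus $G(r_1)>0$. But $z'(r_1)=0$ gives
$$G(r_1)=\frac{2r_1^k}{p+1}\,w_2^2\,(w_1^{p-1}-w_2^{p-1})<0 .$$
So there is no such $r_1$, and $z'>0$ on $(0,\infty)$.

Now $z^{-2}J[w_2]-J[w_1]$ vanishes at $0$ and at infinity, while its derivative $-2z^{-3}z'J[w_2]$ is negative. This is a contradiction. ∎

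## 4. Proof of Theorem 1

For $w\in H^1$ let
$$\mathcal D(w)=\max_{\psi\in D^{1,q}}\int\Big(\psi w^2-\frac1q|\nabla\psi|^q\Big),$$
and define the action by
$$I=A+B-\frac{\Pi}{p+1},\qquad A=\frac12\int|\nabla w|^2+\frac\lambda2\mathcal D(w),\qquad B=\frac\omega2\int w^2 .$$
For $q=2$ we have $\mathcal D=D/2$. We use the following facts from [DSW, Propositions 2.1–2.4]:

* The maximum is attained only at the solution $\phi_w$ of $-\Delta_q\phi_w=w^2$.
* The functional $I$ is $C^1$ on $H^1$, and its critical points are the solutions of (1) in $H^1$.

Let $b=(3q-2)/2$. For $\tau>0$, define $t$ by $\tau=t^{b(p+1)-3}$ and put $w^{[\tau]}(x)=t^bw(tx)$. Then
$$I(w^{[\tau]})=A\tau^{\kappa_1}+B\tau^{\kappa_2}-\frac{\Pi}{p+1}\tau,\qquad \kappa_1=\frac{2b-1}{b(p+1)-3},\quad\kappa_2=\frac{2b-3}{b(p+1)-3}.$$
Since $p>p_q$, we have $0<\kappa_2<\kappa_1<1$. For $w\ne0$ this function of $\tau$ is strictly concave and has a unique, nondegenerate maximum. Call the maximum value $F(w)$. If the maximum is at $\tau=1$, then
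$$\frac{\Pi}{p+1}=\kappa_1A+\kappa_2B,\qquad F(w)=(1-\kappa_1)A+(1-\kappa_2)B .\tag{11}$$

If $u$ is a positive radial solution, the curve $\tau\mapsto u^{[\tau]}$ is $C^1$ in $H^1$ by Lemma 6. Since $I'(u)=0$, its maximum is at $\tau=1$.

**Uniqueness.** Let $u$ be a positive radial solution, and let $w\in H^1_{\rm rad}$ satisfy $\Pi(w)=\Pi(u)$. Then
$$I(w)-I(u)=\frac12\big(\|w\|_V^2-\|u\|_V^2\big)+\frac\lambda2\Big(\mathcal D(w)-\mathcal D(u)-\int\phi_u(w^2-u^2)\Big).$$
The first term is nonnegative by Proposition 8. The second is nonnegative because $\phi_u$ is admissible in the definition of $\mathcal D(w)$, and it vanishes only if $\phi_w=\phi_u$. Hence
$$I(w)\ge I(u),\quad\text{with equality only if }w^2=u^2.\tag{12}$$

Let $\tilde u$ be another positive radial solution, and choose $\tau$ with $\Pi(\tilde u^{[\tau]})=\Pi(u)$. Then
$$I(\tilde u)\ge I(\tilde u^{[\tau]})\ge I(u).$$
Exchanging the roles of $u$ and $\tilde u$ shows that both inequalities are equalities. The first equality forces $\tau=1$, and the second forces $\tilde u=u$.

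The same use of (12) gives
$$I(u)=\min\{F(w):0\ne w\in H^1_{\rm rad}\}.\tag{13}$$

**Existence for $\omega>0$.** Take a nonnegative minimizing sequence for $F$ on $H^1_{\rm rad}\setminus\{0\}$, rescaled so that (11) holds. It is bounded in $H^1$. By (11) and the Sobolev inequality, $\Pi$ stays away from $0$.

By Strauss' lemma, a subsequence has a nonzero weak limit $u$, with strong convergence in $L^{p+1}$. Since $A$ and $B$ are weakly lower semicontinuous, $u$ minimizes $F$.

Rescale $u$ so that its maximum is at $\tau=1$. As that maximum is nondegenerate, $F$ is differentiable and $F'(u)=I'(u)$. So $u$ is a nontrivial nonnegative radial solution, and it is positive by the maximum principle.

**Existence for $\omega=0$.** Here $q=2$. We show that $u_\omega$ converges in $L^2$ as $\omega\downarrow0$. All constants below are independent of $\omega\in(0,1]$.

By (11) and (13), $T+D\le C$. Testing (1) with $u_\omega$ and using (2) gives
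$$T+\lambda D\le\Pi\le C(T+D)^{(2p-1)/3},$$
so $\Pi\ge c$.

Since $D=4\pi\int_0^\infty m^2s^{-2}ds\ge4\pi m(r)^2/r$, we have $m(r)\le C\sqrt r$. Hence $\int_1^\infty su_\omega^2\,ds\le C$. By (4), for $r,R\ge1$,
$$u_\omega(r)\le Cr^{-3/4},\qquad \int_{|x|>R}u_\omega^{p+1}\le CR^{1-3(p-1)/4}.$$
For a fixed large $R$ we therefore have $\int_{B_R}u_\omega^{p+1}\ge c$. Interpolating between $L^2$ and $L^6$ gives $m(R)\ge c$, so $V\ge c/r$ for $r\ge R$.

The proof of Lemma 6 now gives $u_\omega\le Ce^{-\varepsilon\sqrt r}$ outside a fixed ball. Thus the family $(u_\omega)$ is bounded in $H^1$ and precompact in $L^2$. Every limit point as $\omega\downarrow0$ is a nontrivial nonnegative radial solution with $\omega=0$. By uniqueness there is only one, $u_0$, and $u_\omega\to u_0$ in $L^2$. ∎

## 5. Proof of Theorem 2

From now on $q=2$, so $\chi=1-\sigma$. Let $\mathcal Q$ be the quadratic form of $\mathcal L$, and let
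$$\mathcal Q_0(\xi)=\int|\nabla\xi|^2+(V-pu^{p-1})\xi^2 .$$
The Coulomb kernel is positive definite, so $\mathcal Q(\xi)>\mathcal Q_0(\xi)$ for $\xi\ne0$. The second variation in Proposition 8 gives
$$\mathcal Q_0(h)\ge0\qquad\text{for radial $h$ with }\int u^ph=0.\tag{14}$$
Both forms split according to the degree $\ell$ of spherical harmonics.

**Degree $0$.** By (14), $\mathcal Q$ is positive definite on a hyperplane of $H^1_{\rm rad}$. Put $n=\frac32(p-1)>2$ and $\zeta=\frac32u+ru'$. We have
$$I\big(t^{3/2}u(t\,\cdot)\big)=\frac{t^2}2T+\frac\omega2M+\frac{\lambda t}4D-\frac{t^n}{p+1}\Pi .$$
The first derivative vanishes at $t=1$. The second derivative there is
$$\mathcal Q(\zeta)=T-(n-1)\Big(T+\frac\lambda4D\Big)<0 .\tag{15}$$
So the radial Morse index is one. A nonzero radial kernel element would span, with $\zeta$, a plane on which $\mathcal Q\le0$. That plane would meet the hyperplane nontrivially, which is impossible.

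**Degree $1$.** Let $\xi=h(r)x_i/r$. Integration by parts gives $\int_0^\infty u^pu'r^2dr<0$. So we can write $h=h_0+cu'$ with $\int u^ph_0=0$. Since $\mathcal L\partial_iu=0$,
$$\mathcal Q(\xi)=\mathcal Q(h_0x_i/r)\ge\frac13\Big(\mathcal Q_0(h_0)+2\int\frac{h_0^2}{r^2}\Big).$$
By (14), this is positive unless $h_0=0$.

**Degrees $\ell\ge2$.** The operator $-\Delta+V-u^{p-1}$ is nonnegative, because $u>0$ lies in its kernel. The angular term is at least $6/r^2$. So positivity of $\mathcal Q$ in these degrees, and with it Theorem 2, follows from the next lemma.

**Lemma 9.** *If $3\le p<5$, then $(p-1)r^2u^{p-1}\le16/3$.*

*Proof.* A dot denotes $r\,d/dr$. Put $\theta=-ru'/u$ and $X=r^2u^{p-1}$. Then
$$\dot\theta=\theta^2-\theta+X-Y,\qquad \dot X=\big(2-(p-1)\theta\big)X,\qquad\dot Y=(2-\sigma)Y .$$
Define
$$P=\theta^2-\theta-Y+\frac{2X}{p+1}=\dot\theta-\frac{p-1}{p+1}X,\qquad N=(p-1)X-(p+1)\theta\Big(2-\frac{p-1}2\theta\Big).$$
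Then $N(0)=0$ and $\dot N=-(p+1)\big(2-(p-1)\theta\big)P$.

Inequality (10) for $u$ reads $P>\eta(\theta-\alpha)$. So $P>0$ and $\dot\theta>0$ wherever $\theta\ge\alpha$.

Let $r_1$ be a maximum point of $X$. Then $\theta(r_1)=2/(p-1)>\alpha$, and $\theta<2/(p-1)$ on $(0,r_1)$. Moreover
$$(p-1)X(r_1)=N(r_1)+\frac{2(p+1)}{p-1}\le N(r_1)+4 .$$
It remains to show $N(r_1)\le4/3$.

If $P>0$ on $(0,r_1)$, then $N(r_1)\le0$. Otherwise let $r_0$ be the last zero of $P$ in $(0,r_1)$. Then $N(r_1)\le N(r_0)$, and $\theta<\alpha$ on $(0,r_0]$. At $r_0$,
$$\frac{2X}{p+1}=Y+\theta(1-\theta),\qquad 0\le\dot P=\frac{5-p}{p+1}X-(2-\sigma)Y .$$
Eliminating $X$ gives
$$(p-1-2\sigma)Y\le(5-p)\,\theta(1-\theta).\tag{16}$$
Since $p\ge3$, this implies $\chi Y\le1/4$. By (8),
$$\mu\sigma\le\chi(1+2\sqrt Y)\le\chi+\sqrt\chi .$$

On $(0,r_0]$ the function $r^\alpha u$ increases, so $\mu\ge3-2\alpha\ge5/3$ at $r_0$. The inequality $\frac53(1-\chi)\le\chi+\sqrt\chi$ fails for $\chi\le1/3$. Hence $\sigma<2/3$.

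Now (16) gives $(p-1)Y\le3(5-p)\theta(1-\theta)$. Therefore
$$N(r_0)=\frac{p+1}2\big[(p-1)Y-(5-p)\theta\big]\le\frac{(p+1)(5-p)}2\,(2\theta-3\theta^2)\le\frac43 .\qquad∎$$

## 6. Proof of Theorem 3

For $\omega>0$, $\mathcal L$ is a compact perturbation of $-\Delta+\omega$. By Theorem 2 it is invertible on radial functions. Apply the implicit function theorem to (1) with nonlinearity $u_+^p$. The nearby solutions are positive, so Theorem 1 shows that $\omega\mapsto u_\omega$ is $C^1$ into $H^1$.

The derivative $h=\partial_\omega u_\omega$ satisfies $\mathcal Lh=-u$. Hence
$$\frac{dM}{d\omega}=-2\mathcal Q(h),\qquad \langle\mathcal Lh,\zeta\rangle=-\int u\zeta=0 .$$
By (15), $h$ and $\zeta$ are linearly independent. If $\mathcal Q(h)\le0$, then $\mathcal Q\le0$ on the plane they span, which we have seen is impossible. Thus $dM/d\omega<0$.

Section 4 shows that $M\to c_*$ as $\omega\downarrow0$. For large $\omega$ we use the scaling
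$$\tilde u(x)=\rho^{2/(p-1)}u(\rho x),\qquad\tilde\omega=\rho^2\omega,\qquad\tilde\lambda=\rho^{4-4/(p-1)}\lambda .\tag{17}$$
It maps solutions to solutions, and multiplies $I$ and $T$ by $\rho^{\epsilon}$, where $\epsilon=\frac{5-p}{p-1}$.

Take $\rho=\omega^{-1/2}\le1$. Then $\tilde\omega=1$ and $\tilde\lambda\le\lambda$, so $\int\tilde u^2\le C$ by (11) and (13). Hence
$$M\le C\omega^{2/(p-1)-3/2}\to0\qquad\text{as }\omega\to\infty .$$

Finally, there is no positive radial solution with $\omega<0$. Indeed, $v=ru$ would satisfy $v''\le\frac\omega2v$ for large $r$, and would vanish somewhere by Sturm comparison. ∎

## 7. Proofs of Theorem 4 and Corollary 5

We use three known facts.

1. Real finite-energy solutions of (1) are $C^2$, tend to zero and belong to $H^1$, also when $\omega=0$ [BJL, Theorem 1.3].

2. They satisfy the Nehari and Pohozaev identities (see [R] and [IR, Proposition 2.5]):
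$$T+\omega M+\lambda D=\Pi,\qquad \tfrac12T+\tfrac32\omega M+\tfrac54\lambda D=\tfrac3{p+1}\Pi .\tag{18}$$

3. Let $S$ be the Sobolev constant. A nonzero solution $U\in D^{1,2}$ of $-\Delta U=U^5$ has $\int|\nabla U|^2\ge S^{3/2}$. Equality holds only for the Aubin–Talenti functions, which are positive and radial up to sign and translation. For such $U$, by [BE],
$$\int|\nabla w|^2\ge\frac{35}3\int U^4w^2\quad\text{if $w\perp U,\partial_1U,\partial_2U,\partial_3U$ in }L^2(U^4dx).\tag{19}$$

We show that, for $p$ close to $5$, every nontrivial solution $u$ with $I(u)\le I(u_\omega)$ is a translate of $\pm u_\omega$. This proves Theorem 4. Suppose instead that there are counterexamples $u_j$, with parameters $\omega_j$, $\lambda_j$ and $p_j\to5$. We pass to subsequences freely.

**Step 1: two normalizations.** Using (17), a translation and a change of sign, assume $u_j(0)=\|u_j\|_\infty=1$. The equation at $0$ gives $\omega_j+\lambda_j\phi_j(0)\le1$.

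By Kato's inequality, $-\Delta|u_j|\le1$. So the mean of $|u_j|$ over $B_1$ is at least $9/10$. Hence $\phi_j(0)\ge c$, and both $\omega_j$ and $\lambda_j$ are bounded.

Let $\tilde u_j$ be the rescaling (17) for which $\max(\tilde\omega_j,\tilde\lambda_j)=1$. Its scale satisfies $\rho_j\ge c$. Since $\epsilon_j\to0$, we have $\liminf\rho_j^{\epsilon_j}\ge1$.

**Step 2: convergence to a Sobolev optimizer.** By (13), for every nonzero radial $w\in C_c^\infty$,
$$I(\tilde u_j)\le\max_{t>0}\Big[t^3\Big(\frac{T(w)}2+\frac{D(w)}4\Big)+\frac{tM(w)}2-\frac{t^{2p_j-1}}{p_j+1}\int|w|^{p_j+1}\Big].$$
Let $j\to\infty$. Then replace $w$ by $R^{1/2}w(R\,\cdot)$ and let $R\to\infty$, which sends $M$ and $D$ to zero. Optimizing over $w$ gives $\limsup I(\tilde u_j)\le\frac13S^{3/2}$.

By (18),
$$\omega M+\tfrac34\lambda D=\Big(\frac3{p+1}-\frac12\Big)\Pi .$$
So, in both normalizations, $\omega M+\lambda D=o(T)$ and $I=(\frac13+o(1))T$. Consequently
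$$\limsup\rho_j^{\epsilon_j}T(u_j)\le S^{3/2},\qquad \int V_ju_j^2\to0,$$
where $V_j=\omega_j+\lambda_j\phi_j$.

Thus $u_j\rightharpoonup U$ in $D^{1,2}$ and almost everywhere, and $U\ne0$ by Step 1. The potentials $V_j$ are bounded in $L^1_{\rm loc}$, because $\int|\nabla V_j|^2=\lambda_j^2D(u_j)\to0$. By Cauchy–Schwarz, $V_ju_j\to0$ in $L^1_{\rm loc}$. Hence $-\Delta U=U^5$.

Fact 3 now shows that $\rho_j^{\epsilon_j}\to1$, that $u_j\to U$ strongly in $D^{1,2}$, and that $U$ is an Aubin–Talenti function. After a fixed translation and change of sign, $U$ is positive and radial.

**Step 3: convergence of the coefficients.** We claim that
$$f_j:=|u_j|^{p_j-1}\to U^4\quad\text{in }L^{3/2}.\tag{20}$$
The sequence $\tilde u_j$ is bounded in $L^3$. This follows by interpolation between $L^2$ and $L^6$ if $\tilde\omega_j=1$, and by Lions' inequality if $\tilde\lambda_j=1$. Also
$$\int\tilde u_j^6=\rho_j^{3\epsilon_j}\int u_j^6\to\int U^6 .$$
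Put $n_j=\frac32(p_j-1)$, so that $n_j\to6$. The integral $\int|u_j|^{n_j}$ is invariant under (17). By Hölder's inequality,
$$\int f_j^{3/2}=\int|\tilde u_j|^{n_j}\le\Big(\int|\tilde u_j|^3\Big)^{(6-n_j)/3}\Big(\int\tilde u_j^6\Big)^{(n_j-3)/3}\le\int U^6+o(1).$$
Together with convergence almost everywhere, this proves (20).

Testing the equation with the negative part $u_j^-$ gives
$$\int|\nabla u_j^-|^2\le S^{-1}\big\|f_j\mathbf 1_{\{u_j<0\}}\big\|_{3/2}\int|\nabla u_j^-|^2 .$$
The $L^{3/2}$ norm tends to $0$, by (20) and because $U>0$. So $u_j\ge0$, and hence $u_j>0$, for large $j$.

**Step 4: reflections.** For a unit vector $\mathbf e$, put $U_t=U(\cdot-t\mathbf e)$. The functions $t\mapsto\int u_jU_t^5$ converge to $t\mapsto\int UU_t^5$, uniformly in $t$ and $\mathbf e$. The limit has a strict global maximum at $t=0$ and vanishes at infinity. So $\int u_jU_t^5$ is maximal at some $t=t_j(\mathbf e)$, which tends to $0$ uniformly in $\mathbf e$. At this $t$,
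$$\int u_jU_t^4\,\partial_{\mathbf e}U_t=0 .$$

Let a bar denote reflection in the plane $\{x\cdot\mathbf e=t\}$, and put $w=u_j-\bar u_j$. By the last identity and the oddness of $w$, it is orthogonal in $L^2(U_t^4dx)$ to $U_t$ and to all its first derivatives. Moreover,
$$\int(\phi_ju_j-\bar\phi_j\bar u_j)\,w=\frac12\int(\phi_j+\bar\phi_j)w^2+\frac12\int|\nabla(\phi_j-\bar\phi_j)|^2\ge0 .$$
Subtract the equations for $u_j$ and $\bar u_j$, and test with $w$. Using (19) and (20), we get
$$\int|\nabla w|^2\le p_j\int\max(f_j,\bar f_j)\,w^2\le\Big(\frac37+o(1)\Big)\int|\nabla w|^2,$$
uniformly in $\mathbf e$. So $w=0$ for all $\mathbf e$ once $j$ is large.

Thus $u_j$ has a plane of symmetry normal to every direction. All these planes contain the barycenter of the compactly supported function $(u_j-\frac12)_+$, so $u_j$ is radial about that point. By Theorem 1 it is a translate of the positive radial solution. This contradiction proves Theorem 4. ∎

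**Proof of Corollary 5.** Optimizers of (2) exist, with or without the radial restriction [MMV]. After multiplication by a constant and a dilation, they solve (1) with $\omega=0$ and $\lambda=1$.

If $w$ is a radial optimizer, so is $|w|$. By Theorem 1, $|w|$ is a multiple of a dilate of $u_0$. In particular it is positive, so $w=\pm|w|$.

For any nontrivial solution with $\omega=0$ and $\lambda=1$, (18) shows that $T$, $D$ and $\Pi$ are fixed positive multiples of $I$. Hence
$$\Pi\,T^{-(5p-7)/6}D^{-(5-p)/6}=c\,I^{-(2p-4)/3},$$
with $c$ depending only on $p$. So every rescaled optimizer is a ground state, and Theorem 4 applies. ∎
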